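\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\H{\mathcal H}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\P{\mathcal P}
\def\W{\mathcal W}
\def\FF{\mathbf F}
\def\HH{\mathrm H}
\def\e{\varepsilon}
\def\pa{\partial}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\conv}{conv}
\newcommand\res{\mathbin{\llcorner}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Minimizers in deformation classes]{Minimizers of parametric elliptic functionals in deformation classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

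\begin{document}

\begin{abstract}
The compactness principle of De Philippis, De Rosa and Ghiraldin produces a limit set for the anisotropic Plateau problem, but does not say that this set is a competitor. We prove that for hypersurfaces of $\R^n$, $n\ge4$, it is one up to a null set, in every class which is stable under continuous deformations. The integrand is only continuous and elliptic, and the boundary is any compact neighbourhood retract. For films parametrized by a polyhedron the boundary may be any compact set, and in this generality existence fails in all other dimensions and codimensions. For the area functional and a smooth solid boundary the deformation can be taken Lipschitz, which solves David's sliding problem in that case.
\end{abstract}

\maketitle

\section{Introduction and Main Result}

This paper concerns the last step of the direct method for the Plateau problem among sets. Continuing \cite{DGM,DDG16,DLDRG}, De Philippis, De Rosa and Ghiraldin \cite{DDG} proved that the energy measures of a minimizing sequence converge to the energy measure of a rectifiable set $K$. They conclude that $K$ is a minimizer \emph{if it belongs to the class of competitors}. Their integrand is $C^1$ and satisfies the atomic condition. For classes closed under Lipschitz deformations these two hypotheses are now known to be unnecessary: see \cite{FK,HP,DK} and, for the most general statement, Labourie \cite{Lab}.

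The proviso has remained. It can be checked when spanning is defined by \v Cech homology or by linking, because such conditions pass to the limit. In David's sliding problem \cite{David14} the competitors are the deformations of a given set, and membership of $K$ is an open problem, see the introductions of \cite{FK,Lab}. The existence results that we know of are two-dimensional and rest on a description of the singularities \cite{Fang,DL}. Here we remove the proviso for hypersurfaces of dimension at least three.

\bigskip
We fix some notation. Let $1\le d\le n-1$ and $I=[0,1]$. The boundary $H\subset\R^n$ is a nonempty compact set, and $M:=\R^n\setminus H$. Integrands are continuous functions $F:\R^n\times G(n,d)\to[\lambda,\Lambda]$ with $\lambda>0$. For a $d$-rectifiable set $E$, that is, one covered up to an $\H^d$-null set by countably many $C^1$ manifolds, we put
\[
\FF(E):=\int_E F(x,T_E(x))\,d\H^d(x).
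\]
Given a class $\P(H)$ of bounded, relatively closed, $d$-rectifiable subsets of $M$, we consider
\begin{equation}\label{plateau}
m_0:=\inf\{\FF(E):E\in\P(H)\}.
\end{equation}

\begin{definition}[Elliptic integrand, cf.\ \cite{Alm68,FK}]
The integrand $F$ is \emph{elliptic} if the following holds for all $x\in\R^n$ and $T\in G(n,d)$. Let $D$ be the unit disc of $T$, and let $S\supset\pa D$ be a compact set of finite $\H^d$ measure which has no Lipschitz retraction onto $\pa D$. If $S_r$ is the rectifiable part of $S$, then
\[
\int_{S_r}F(x,T_S(y))\,d\H^d(y)+\H^d(S\setminus S_r)\max F(x,\cdot)\ \ge\ F(x,T)\,\H^d(D).
\]
\end{definition}

The area is elliptic, and so is every integrand with the atomic condition \cite{DK}. If $d=n-1$, it suffices that $F(x,\cdot)$ be a norm as a function of the normal, with no smoothness or strict convexity. Indeed, let $v$ be a subgradient of this norm at the normal of $T$. The projection of $S$ onto $T$ along $v$ covers $D$, and the area formula gives the inequality.

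\begin{definition}[Stable classes]
The class $\P(H)$ is \emph{stable} if $\varphi(E)\setminus H\in\P(H)$ whenever $E\in\P(H)$, the map $\varphi:\R^n\to\R^n$ is continuous, $\varphi=\Id$ on $H$, and $\varphi(E)\setminus H$ is rectifiable. It is \emph{Lipschitz-stable} if this holds for Lipschitz maps $\varphi$.
\end{definition}

There are two main examples.

\emph{Sliding classes.} Let $E_0$ be compact. Consider the rectifiable sets $\varphi_1(E_0)\setminus H$, where $\varphi_t:E_0\to\R^n$ is a homotopy with $\varphi_0=\Id$ and $\varphi_t(E_0\cap H)\subset H$. They form a stable class. Requiring $\varphi_1$ to be Lipschitz gives David's class, in the form used in \cite{DGM,DDG16}, and this class is Lipschitz-stable.

\emph{Parametrized films.} By a \emph{polyhedral pair} $(P,U)$ we mean a finite simplicial complex $P$ and a subcomplex $U$ such that the simplices not in $U$ have dimension at most $d$. For a continuous $f:U\to H$, let $\mathcal E(f)$ be the class of the rectifiable sets $\varphi(P)\setminus H$, where $\varphi:P\to\R^n$ is a continuous extension of $f$. This class is stable. By the homotopy extension property, letting $f$ slide in $H$ changes neither the infimum nor its attainment.

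We start from the following form of the compactness principle. It is Labourie's direct method \cite{Lab} in the open set $M$, together with the density bound of \cite[Section 2, Step 2]{DDG}, which only uses $\lambda\le F\le\Lambda$.

\begin{theorem}[\cite{DDG,Lab}]\label{t:compact}
Let $F$ be elliptic, let $\P(H)$ be Lipschitz-stable with $m_0<\infty$, and let $\{K_j\}$ be a minimizing sequence. Up to a subsequence,
\[
F(\cdot,T_{K_j})\,\H^d\res K_j\ \stackrel{*}{\rightharpoonup}\ F(\cdot,T_K)\,\H^d\res K\qquad\text{in }M,
\]
where $K$ is relatively closed in $M$ and $d$-rectifiable. For some $\theta_0>0$ one has $\H^d(K\cap B_{x,r})\ge\theta_0r^d$ for all $x\in K$ and $r<\dist(x,H)$. In particular $K$ is bounded and $\FF(K)\le m_0$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{t:main}
In the setting of Theorem \ref{t:compact}, let $d\ge3$ and assume one of the following:
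\begin{itemize}
\item[(i)] $d=n-1$, $H$ is a retract of one of its neighbourhoods, and $\P(H)$ is stable;
\item[(ii)] $\P(H)=\mathcal E(f)$, and either $d=n-1$ or the cohomology group $\HH^d(P,U;\Z)$ is finite;
\item[(iii)] $d=n-1$, $F\equiv1$, and $H$ is the closure of a bounded open set with smooth boundary.
\end{itemize}
Then there is an $\H^d$-null set $N$ such that $K\cup N\in\P(H)$. In particular $\FF(K)=m_0$, and the infimum in \eqref{plateau} is attained.
\end{theorem}

In (ii) nothing is assumed on the compact set $H$. In this generality the range $d=n-1\ge3$ is exactly the one in which every problem has a solution.

\begin{theorem}\label{t:sharp}
If $d\le n-2$ or $d\le2$, there are a compact set $H\subset\R^n$ and a continuous $f:\pa I^d\to H$ such that the infimum of $\H^d$ in $\mathcal E(f)$ is not attained.
\end{theorem}

\begin{remark}
Case (i) solves the sliding problem with continuous deformations for every initial set of finite energy, when $H$ is, for instance, a compact submanifold or a polyhedron. Case (iii) solves it with Lipschitz deformations. As in \cite{DDG}, the part of a competitor which lies in $H$ is not counted. This makes no difference if $\H^d(H)=0$. The finiteness condition in (ii) holds in every codimension when $P$ is a connected non-orientable manifold with boundary $U$.
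\end{remark}

\begin{remark}
We do not solve the sliding problem in full. The boundaries in Theorem \ref{t:sharp} are wild. For smooth $H$ we leave open the case $d=2$, and the case $d\le n-2$ with $\HH^d(P,U;\Z)$ infinite. We also do not obtain Lipschitz maps for anisotropic integrands, or for a boundary of dimension $n-2$. For anisotropic integrands one missing ingredient is that $\R^n\setminus K$ has locally finitely many components. For quasiminimal sets this is an open question when $n\ge4$ \cite{LT}.
\end{remark}

\begin{remark}
The usual approach is to look for a retraction of a neighbourhood of $K\cup H$ onto $K\cup H$. We do not construct one. Instead we map the competitor into the union of $K\cup H$ and a null set, and we show that the only obstruction is one cohomology class (Theorem \ref{t:ext}).

That the Hurewicz theorem makes mapping problems homological for $d\ge3$ is an idea of White \cite{White83,White84}, who counted area with multiplicity. Infinite sums of spheres come from the homotopy theory of wild spaces \cite{EK,Mel,Bra}. Filling a cube by recursion on nested subcubes is a device of Wenger and Young \cite{WY}. The first example in Theorem \ref{t:sharp} is based on the solenoid, as in Steenrod \cite{Ste}.
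\end{remark}

\section{An extension theorem}\label{s:ext}

In this section $3\le d\le n-1$. Let $(P,U)$ be a polyhedral pair and $A:=\HH^d(P,U;\Z)$. This group is generated by the classes $\bar c$ of the oriented $d$-simplices $c\not\subset U$. There is one relation $\sum_c[c:b]\,\bar c=0$ for each $(d-1)$-simplex $b\not\subset U$, where $[c:b]$ is the incidence number. Hence $[P]:=\sum_cc\otimes\bar c$ is a relative cycle with coefficients in $A$.

Let $g:P\to\R^n$ be a continuous extension of $f:U\to\R^n$, and let $V$ be an open set disjoint from $f(U)$. The map $g:g^{-1}(V)\to V$ is proper, so it carries $[P]$ to a class in the locally finite homology of $V$. We denote its Poincar\'e dual by
\[
\ell(f,V)\in\HH^{n-d}(V;A).
\]
It is determined by $g_*[P]\in\HH_d(\R^n,\R^n\setminus V;A)$, so it depends only on the homotopy class of $f$ in $\R^n\setminus V$. It is compatible with restriction to smaller open sets, and it vanishes if some extension of $f$ misses $V$.

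\begin{theorem}\label{t:ext}
Let $X\subset\R^n$ be compact, and let $f:U\to X$ be continuous with $\ell(f,\R^n\setminus X)=0$. Then $f$ has a continuous extension $\psi:P\to\R^n$ with $\H^d(\psi(P)\setminus X)=0$.
\end{theorem}

Call a continuous map into $\R^n$ \emph{admissible} if the part of its image outside $X$ is $\H^d$-null. For a convex set $\Omega$, let $\Pi(\Omega)$ be the $(d-1)$-th homology group of the complex of admissible singular chains in $\Omega$. We write $z\sim z'$ in $\Omega$ if two cycles have the same class in $\Pi(\Omega)$. A \emph{sphere} is an admissible map defined on $\pa I^d$. We regard it as a cycle through a fixed triangulation of $\pa I^d$.

\begin{lemma}\label{l:hur}
\emph{(a)} Every class in $\Pi(\Omega)$ contains a sphere.

\emph{(b)} Let $I_1,\dots,I_k$, $k\ge0$, be disjoint homothetic copies of $I^d$ in its interior. Let $z,z_1,\dots,z_k$ be spheres with $z\sim\sum_iz_i$ in $\Omega$. Then there is an admissible map $I^d\setminus\bigcup_i\operatorname{int}I_i\to\Omega$ which equals $z$ on $\pa I^d$ and, after rescaling, $z_i$ on $\pa I_i$.
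\end{lemma}

\begin{proof}
The singular simplices of the chains involved, together with their faces, glue to a finite $\Delta$-complex $W$ with an admissible map $\omega:W\to\Omega$. The given cycles and spheres lift to $W$, and so does the homology in (b). Let $W'$ be $W$ with a cone attached along its $(d-2)$-skeleton $W_0$.

To extend $\omega$ to $W'$, fix $p\in\omega(W)$ and triangulate $W_0\times(0,1]$ by simplices whose diameters tend to $0$ as $t\to0$. Then interpolate affinely the values at the vertices of
\begin{equation}\label{cone}
(y,t)\mapsto(1-t)\,\omega(y)+tp.
\end{equation}
This adds countably many simplices of dimension at most $d-1$ to the image, so the extension is admissible.

Now $W'$ is $(d-2)$-connected and $d-1\ge2$. By the Hurewicz theorem every class in $\HH_{d-1}(W')$ is spherical, and a map from the boundary of the perforated cube to $W'$ extends as soon as its homology class vanishes. It remains to compose with $\omega$.
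\end{proof}

In all our trees each node $v$ has finitely many children, which we denote by $v'$.

\begin{lemma}\label{l:rec}
To each node $v$ of a rooted tree assign a compact convex set $\Omega_v$ and an admissible cycle $z_v$ in $\Omega_v$. Assume that $\Omega_{v'}\subset\Omega_v$, that along every infinite branch the sets $\Omega_v$ decrease to a point of $X$, and that $z_v\sim\sum_{v'}z_{v'}$ in $\Omega_v$ for every $v$. Then $z_v\sim0$ in $\Omega_v$ for every $v$.
\end{lemma}

\begin{proof}
It suffices to treat the root. By Lemma \ref{l:hur}(a) we may assume that all the $z_v$ are spheres. Choose cubes $I_v$, with $I^d$ at the root, such that the $I_{v'}$ are disjoint, lie in the interior of $I_v$, and have at most half its side. Lemma \ref{l:hur}(b) gives admissible maps $I_v\setminus\bigcup_{v'}\operatorname{int}I_{v'}\to\Omega_v$ which agree on common boundaries.

Every remaining point of $I^d$ corresponds to an infinite branch, and we send it to the point $\bigcap\Omega_v\in X$. The resulting map is continuous, because it sends $I_v$ into $\Omega_v$. It is admissible, because its image lies in the union of $X$ and countably many null sets.
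\end{proof}

After a similarity we may assume that $X$ lies in the interior of $Q_0:=I^n$. Let $\W$ be a locally finite triangulation of $\R^n\setminus X$ in which $\pa Q_0$ is a subcomplex and every simplex satisfies $\diam e\le\frac12\dist(e,X)$. By a \emph{chain of $\W$} we mean a possibly infinite integer combination of oriented simplices contained in $Q_0$. The next lemma gives a meaning to the infinite sum $\sum a_e\,\pa e$.

\begin{lemma}\label{l:sum}
To every $d$-chain $a=\sum a_ee$ of $\W$, and every convex set $\Omega$ containing a neighbourhood of $\overline{\spt a}$, one can associate a class $\sigma(a)\in\Pi(\Omega)$. It is additive in $a$ and compatible with inclusions of convex sets, and
\begin{itemize}
\item[(a)] $\sigma(a)=[\pa a]$ if $a$ is finite;
\item[(b)] $\sigma(\pa w)=0$ in $\Pi(\R^n)$ for every $(d+1)$-chain $w$ of $\W$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: the tree.} The nodes of level $k$ are the closed dyadic cubes $v\subset Q_0$ of side $2^{-k}$ which meet $X$. Let $p_v$ be the centre of $v$, and let $\kappa v$ be the concentric cube with $\kappa$ times its side. To each simplex $e\subset Q_0$ assign a \emph{home}, namely a node $v$ of maximal level with $e\subset3v$. A simplex with home of level $k$ has $\dist(e,X)\ge2^{-k}/3$. So each node is the home of finitely many simplices.

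\medskip\noindent
\emph{Step 2: one sphere for each node.} We define maps $s_v(a):I^{d-1}\to3v$ which equal $p_v$ on $\pa I^{d-1}$. Choose disjoint subcubes of $I^{d-1}$, one for each child $v'$ and $|a_e|$ for each $e$ with home $v$.
\begin{itemize}
\item On the middle half of the subcube of $v'$ put a rescaled copy of $s_{v'}(a)$.
\item On the middle half of a subcube of $e$ put a Lipschitz map onto $\pa e$, of degree $\operatorname{sign}a_e$, which is constant on the boundary.
\item On the rest of each subcube move along a segment to $p_v$. Outside the subcubes take the value $p_v$.
\end{itemize}
As in Lemma \ref{l:rec}, this recursion defines admissible maps, with the infinite branches sent to $X$. We regard $s_v(a)$ as a sphere which is constant on all faces of $I^d$ but one. It factors through a star of segments with a sphere attached at each end, and has degree one on each of these spheres. Therefore
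\begin{equation}\label{pinch}
s_v(a)\sim\sum_{v'}s_{v'}(a)+\sum_{e\text{ with home }v}a_e\,\pa e\qquad\text{in }3v.
\end{equation}
Lemma \ref{l:rec}, applied to $z_v=s_v(a+b)-s_v(a)-s_v(b)$, gives
\begin{equation}\label{add}
s_v(a+b)\sim s_v(a)+s_v(b)\qquad\text{in }3v.
\end{equation}
In particular $s_v(a)\sim0$ if no simplex of $a$ has its home at or below $v$.

\medskip\noindent
\emph{Step 3: definition of $\sigma$.} Put
\[
\sigma_k(a):=\sum_{v\text{ of level }k}s_v(a)+\sum_{e\text{ with home of level}<k}a_e\,\pa e,
\]
where the first sum only includes the nodes at or below which some simplex of $a$ has its home. For large $k$ these nodes satisfy $3v\subset\Omega$. By \eqref{pinch} the class of $\sigma_k(a)$ in $\Pi(\Omega)$ is then independent of $k$, and we call it $\sigma(a)$. Additivity follows from \eqref{add}, and (a) is clear.

\medskip\noindent
\emph{Step 4: proof of \emph{(b)}.} Let $w_v$ be the part of $w$ with homes at or below $v$, and let $w_v^0$ be the finite part with home $v$. Then $\pa w_v$ is supported in $3v$, and
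\[
\pa w_v=\sum_{v'}\pa w_{v'}+\pa w^0_v,\qquad\sigma(\pa w_v^0)=[\pa\pa w_v^0]=0.
\]
So Lemma \ref{l:rec} applies to the classes $\sigma(\pa w_v)\in\Pi(5v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ext}]
\emph{Step 1: a first extension.} Extend $f$ to a continuous map $g:P\to Q_0$, and put $O:=P\setminus g^{-1}(X)$. To each $d$-simplex $c\not\subset U$ we associate a tree with root $c$. A simplex contained in $O$ is a leaf. The children of any other simplex are the $d$-simplices of its barycentric subdivision, oriented coherently.

The leaves form a locally finite family in $O$. So we can triangulate $O$ in such a way that the leaves and the traces of the simplices of $P$ are subcomplexes. After a further subdivision, $g:O\to\R^n\setminus X$ has a simplicial approximation with values in $\W$ \cite[Theorem 16.5]{Mun}. This approximation differs from $g$ by at most $\frac12\dist(g,X)$. We may therefore substitute it for $g$ on $O$, without affecting the continuity of $g$ or the set $g^{-1}(X)$.

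Now $g$ is admissible on $U$, on the $(d-1)$-skeleton of $P$, and on the boundary of every node $D$. Since $g|_O$ is proper, $\beta_D:=g_\#(D\cap O)$ is a $d$-chain of $\W$. We claim that
\begin{equation}\label{cell}
[g|_{\pa c}]=\sigma(\beta_c)\qquad\text{in }\Pi:=\Pi(\R^n).
\end{equation}
For a node $D$ of level $k$, let $\Omega_D$ be the closed $2^{-k}$-neighbourhood of $\conv g(D)$, and put
\[
z_D:=[g|_{\pa D}]-\sigma(\beta_D)\in\Pi(\Omega_D).
\]
If $D$ is a leaf, then $z_D=0$ by Lemma \ref{l:sum}(a). Otherwise $z_D=\sum z_{D'}$ by additivity. An infinite branch shrinks to a point of $g^{-1}(X)$. Hence Lemma \ref{l:rec} gives \eqref{cell}.

\medskip\noindent
\emph{Step 2: the obstruction vanishes.} The cycle $\beta:=\sum_c\beta_c\otimes\bar c$ is dual to $\ell(f,\R^n\setminus X)$. So $\beta=\pa w$ for a locally finite simplicial chain $w$ in $\R^n\setminus X$ with coefficients in $A$.

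We may take $w$ supported in $Q_0$. Indeed, discarding the part of $w$ outside $Q_0$ changes $\pa w$ by a $d$-cycle in $\pa Q_0$. If $d<n-1$, this cycle bounds in $\pa Q_0$. If $d=n-1$, it is a multiple of the boundary of the chain $Q_0\setminus X$.

As $A$ is finitely generated, the group of $A$-valued chains is the tensor product of the group of integer chains with $A$. By \eqref{cell} and Lemma \ref{l:sum}(b),
\begin{equation}\label{obstr}
\sum_c[g|_{\pa c}]\otimes\bar c=(\sigma\otimes\Id)(\beta)=0\qquad\text{in }\Pi\otimes A.
\end{equation}

\medskip\noindent
\emph{Step 3: conclusion.} By the presentation of $A$, \eqref{obstr} means that there are classes $\xi_b\in\Pi$, one for each $(d-1)$-simplex $b\not\subset U$, with $[g|_{\pa c}]=\sum_b[c:b]\,\xi_b$ for all $c$. Represent $-\xi_b$ by a sphere. Change $g$ in the interior of $b$ by taking the connected sum with this sphere along a segment. The new map is admissible on the $(d-1)$-skeleton, and $[g|_{\pa c}]=0$ for all $c$. Lemma \ref{l:hur}(b) with $k=0$ extends it admissibly to every $c$.
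\end{proof}

\section{Proof of Theorem \ref{t:main}(i)--(ii) and of Theorem \ref{t:sharp}}\label{s:main}

When $d=n-1$ and $E\subset M$ is relatively closed, we write
\[
L(E):=\operatorname{im}\big(\HH_1(M\setminus E)\to\HH_1(M)\big).
\]
If $H$ is a neighbourhood retract, it is a retract of a compact polyhedron. Then $\HH_1(M)\cong\check\HH^{n-2}(H)$ is finitely generated, and so is each $L(E)$.

\begin{lemma}\label{l:poly}
Let $d=n-1$, let $H$ be a neighbourhood retract, and let $E\subset M$ be bounded, relatively closed and rectifiable. Then there are a polyhedral pair $(P,U)$ with $H\subset U$, a retraction $f:U\to H$, and a Lipschitz map $\pi:E\cup H\to P$ which fixes $H$, such that $\ell(f,M\setminus K)=0$ whenever $L(K)\subset L(E)$.
\end{lemma}

\begin{proof}
Choose finitely many loops in $M\setminus E$ which generate $L(E)$, and let $3\delta$ be their distance from $E\cup H$. Take a grid of cubes of diameter less than $\delta$, and let $U$ be the union of the cubes which meet $H$. If the grid is fine enough, the given retraction restricts to a map $f:U\to H$ with $|f-\Id|\le\delta$.

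Let $P$ be the union of $U$ and of the boundaries of the other cubes which meet $E$. Let $\pi$ be the identity on $U$, and in each of these other cubes the radial projection from an interior point not in $E$.

The map $f$ extends to $g:P\to\R^n$ with $|g-\Id|\le\delta$, and $g$ misses the loops. So $\ell(f,M)\in\operatorname{Hom}(\HH_1(M),A)$ vanishes on $L(E)$. If $L(K)\subset L(E)$, its restriction to $M\setminus K$ is therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}, cases \emph{(i)} and \emph{(ii)}]
Put $X:=K\cup H$, a compact set. It suffices to find
\begin{equation}\label{goal}
E\in\P(H)\quad\text{with}\quad\H^d(E\setminus K)=0.
\end{equation}
Indeed, then $m_0\le\FF(E)\le\FF(K)\le m_0$, so $\H^d(K\setminus E)=0$. Since $E$ is relatively closed, the density bound gives $K\subset E$.

\medskip\noindent
\emph{Step 1: avoiding $K_j$.} Let $Z\subset\R^n\setminus X$ be a compact polyhedron of dimension at most $n-d$, and let $\delta<\dist(Z,X)$. We claim that for every large $j$ some translate $Z+y$ with $|y|<\delta$ misses $K_j$.

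Let $V$ be the closed $\delta$-neighbourhood of $Z$. By weak convergence, $\H^d(K_j\cap V)\to0$. Apply Fubini's theorem along each simplex of $Z$. It shows that the set of $|y|<\delta$ for which $Z+y$ meets $K_j$ has Lebesgue measure at most $C\H^d(K_j\cap V)$. This proves the claim. Note that $Z$ and $Z+y$ are homotopic in $M$.

\medskip\noindent
\emph{Step 2: case \emph{(i)}.} Apply Step 1 to a finite union of polygonal loops which generate $L(K)$. We get
\begin{equation}\label{LL}
L(K)\subset L(K_j)\qquad\text{for all large }j.
\end{equation}
Fix such a $j$, and apply Lemma \ref{l:poly} to $K_j$. Theorem \ref{t:ext} gives an extension $\psi$ of $f$ with $\H^d(\psi(P)\setminus X)=0$. The map $\psi\circ\pi$ fixes $H$ and extends continuously to $\R^n$. So $E:=\psi(\pi(K_j))\setminus H$ satisfies \eqref{goal}.

\medskip\noindent
\emph{Step 3: case \emph{(ii)}.} Here $K_j\cup H$ contains the image of an extension of $f$, so $\ell(f,M\setminus K_j)=0$. Triangulate $\R^n\setminus X$, and let $Z$ be a finite subcomplex. By Step 1, $\ell(f,M)$ vanishes on the $(n-d)$-skeleton of $Z$, and hence on $Z$.

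If $d=n-1$, this gives $\ell(f,\R^n\setminus X)=0$, because $\HH^1(\,\cdot\,;A)=\operatorname{Hom}(\HH_1(\cdot),A)$. If $A$ is finite, fix a cocycle representing this class. Its primitives on the finite subcomplexes form an inverse system of nonempty finite sets, so it has a global primitive. In both cases Theorem \ref{t:ext} applies, and $E:=\psi(P)\setminus H$ satisfies \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
An example in $\R^n$ is also an example in every larger space, by orthogonal projection. So we only treat the cases $(d,n)=(1,2)$, $(d,n)=(2,3)$, and $n=d+2$ with $d\ge2$.

Let $S\subset\R^{n-d+1}$ be compact, and let $a,b\in S$ be such that the path component of $b$ accumulates at $a$. Put $P=I\times I^{d-1}$, $U=\pa P$, and
\[
H:=(S\times I^{d-1})\cup(\conv S\times\pa I^{d-1}),\qquad f(t,y):=\big((1-t)a+tb,\,y\big).
\]
Let the path $\gamma$ go along a short segment from $a$ to a point $a'$, and then within $S$ to $b$. The map $(\gamma(t),y)$ has boundary values homotopic to $f$ in $H$. Its image outside $H$ lies in $[a,a']\times I^{d-1}$. Thus $m_0=0$. We assume that $\varphi$ extends $f$ and that $N:=\varphi(P)\setminus H$ is $\H^d$-null, and we derive a contradiction for suitable $S$.

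\medskip\noindent
\emph{The case $n=d+2$.} Let $S\subset\R^3$ be the dyadic solenoid $\varprojlim\R/2^k\Z$, with coordinates $\vartheta_k$, $k\ge0$. Its path components are dense. Take $a=0$, and take $b$ such that $\vartheta_0(b)=0$ and $(\vartheta_k(b))_k$ is a $2$-adic integer not in $\Z$.

Write $\varphi=(\varphi',\varphi'')\in\R^3\times\R^{d-1}$. By Eilenberg's inequality there is an interior point $y$ of $I^{d-1}$ such that $N\cap(\R^3\times\{y\})$ is $\H^1$-null. Let $Z:=\{\varphi''=y\}$. The set $\varphi'(Z)\setminus S$ is locally compact and totally disconnected. So it splits into relatively open compact pieces whose diameters tend to zero near $S$. Sending each piece to a nearest point of $S$, we obtain a continuous $h:Z\to S$ with $h(0,y)=a$ and $h(1,y)=b$.

Extend $\vartheta_k\circ h$ to a map $\Theta_k$ on a neighbourhood $O_k\subset O_0$ of $Z$, with $\Theta_k=\Theta_0$ modulo $1$. Approximate $\varphi''$ by smooth maps which equal $(t,y')\mapsto y'$ near $\pa P$ and have $y$ as a regular value. The preimages of $y$ are oriented $1$-manifolds with boundary $(1,y)-(0,y)$. For good approximations they lie in $O_k$ and are homologous to each other in $O_0$. So the variation of $\Theta_0$ along them is a fixed integer. This integer is congruent to $\vartheta_k(b)$ modulo $2^k$ for every $k$, contrary to the choice of $b$.

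\medskip\noindent
\emph{The case $n=d+1\le3$.} Let $S\subset\R^2$ be the closure of the graph of $\sin(1/x)$ over $(0,1/\pi]$, and take $a=0$ and $b=(1/\pi,0)$. A continuum which meets $H$ and has $\H^1$-null part outside $H$ lies in $H$, as one sees by applying $\dist(\cdot,H)$. For $d=1$ it follows that $\varphi$ joins $a$ to $b$ in $S$, which is impossible.

Let $d=2$. Choose $c_k\downarrow0$ in $(0,1/\pi)$ such that $(-1)^k\sin(1/c_k)\ge\frac12$ and $\H^1(N\cap\{x_1=c_k\})=0$. The level set $\{\varphi_1=c_k\}$ contains a continuum $Y_k$ joining $(\pi c_k,0)$ to $(\pi c_k,1)$, and $\varphi(Y_k)\subset H$. Likewise, $\{\varphi_3=\frac12\}$ contains a continuum joining the two vertical sides of the square. So there is a path from the right side to the left side in $\{0<\varphi_3<1\}$.

The continuum $Y_k$ separates $Y_{k+1}$ from the right side. Hence the first times at which the path meets $Y_k$ increase with $k$, and so converge. At these times $\varphi_2=\sin(1/c_k)$, which does not converge. This contradicts the continuity of $\varphi$.
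\end{proof}

\section{Solution of the Plateau problem in David's formulation}\label{s:lip}

In this section $d=n-1\ge3$, $F\equiv1$, and $H$ is the closure of a bounded open set with smooth boundary. Let $K\subset M$ be bounded and rectifiable, of finite measure, and equal to the support of $\H^d\res K$ in $M$. We call $K$ \emph{topologically minimal} if $\H^d(K)\le\H^d(K')$ for every bounded, relatively closed, rectifiable $K'\subset M$ with $L(K')\subset L(K)$.

\begin{proposition}\label{p:lip}
Let $K$ be topologically minimal. Let $E\subset M$ be bounded, relatively closed and rectifiable, with $L(K)\subset L(E)$. Then there is a Lipschitz map $\varphi:\R^n\to\R^n$ which fixes $H$ and satisfies $\H^d(\varphi(E)\setminus(K\cup H))=0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}, case \emph{(iii)}]
Let $\mathcal L$ be the class of the bounded, relatively closed, rectifiable sets $E$ with $L(E)\subset L(K)$. Alexander duality identifies $L(E)$ with the image of $\check\HH^{n-2}(E\cup H)\to\check\HH^{n-2}(H)$, so $\mathcal L$ is stable. Apply Theorem \ref{t:compact} to a minimizing sequence in $\mathcal L$. By \eqref{LL}, its limit $K^*$ belongs to $\mathcal L$. So $K^*$ minimizes in $\mathcal L$ and is topologically minimal.

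For large $j$ we have $L(K^*)\subset L(K)\subset L(K_j)$. Proposition \ref{p:lip}, applied to $K^*$ and $K_j$, gives $\H^d(K^*)\ge m_0\ge\H^d(K)$. Hence $K$ is topologically minimal too. Proposition \ref{p:lip}, applied to $K$ and $K_j$, now gives \eqref{goal}.
\end{proof}

From now on $K$ is topologically minimal and $X:=K\cup H$. Given a constant $C_0$, let $\rho(x)$ be the supremum of the radii $r\in(0,1]$ for which there is a $C_0$-Lipschitz map $B_{x,r}\to X$ fixing $X\cap B_{x,r}$. If there is no such radius, put $\rho(x)=0$. The function $\rho$ is $1$-Lipschitz, and $\rho\ge\min\{1,\dist(\cdot,X)\}$.

\begin{lemma}\label{l:reg}
\emph{(a)} For $x\in\overline M$ and $r>0$, some neighbourhood of $x$ meets only finitely many components of $B_{x,r}\setminus X$.

\emph{(b)} Let $\alpha:=d-\frac32$, and let $C_0=C_0(n)$ be large. There is a constant $C$ such that, for all $x\in\R^n$ and $R,t\in(0,1]$, the set $\{\rho\le tR\}\cap B_{x,R}$ is covered by $Ct^{-\alpha}$ balls of radius $tR$.
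\end{lemma}

Part (a) adapts the argument of Massari and Tamanini \cite{MT} for minimal partitions. We use the following three regularity theorems. Consider an integral varifold which is close enough, as a varifold in a ball, to one of these multiplicity one cones:
\begin{itemize}
\item a hyperplane, the varifold being stationary (Allard \cite{All});
\item $\mathbf Y$, the union of three half-hyperplanes meeting at $120^\circ$, the varifold being stationary (Simon \cite{Sim}, see also \cite{CES});
\item a half-hyperplane orthogonal to a nearly flat wall, the varifold being stationary with free boundary on the wall (Gr\"uter and Jost \cite{GJ}).
\end{itemize}
Then in a smaller ball its support is a $C^1$-small perturbation of the cone.

\begin{proof}
\emph{Step 1: doubling.} The set $K$ is stationary for vector fields tangent to $\pa H$, because their flows preserve $L(K)$. By the monotonicity formulas of \cite{All,GJ}, $\H^d(K\cap B_{x,r})$ is comparable to $r^d$ for $x\in\overline K$ and small $r$. It follows that $\H^d(\overline K\cap\pa H)=0$. By Allard's theorem, almost every point of $K$ is regular.

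Following \cite{David09}, let $B'\Subset B$ be balls, with $B'$ closed. A closed rectifiable set $S'$ is a \emph{competitor} for $S$ if $S'=S$ outside $B'$, and any two points outside $B'$ which are joined in $B\setminus S'$ are also joined in $B\setminus S$. We call $S$ \emph{minimal} for a continuous Riemannian metric if no competitor has smaller area. The image of $S$ under a Lipschitz deformation in $B'$ is a competitor. Indeed, after smoothing the deformation, the preimage of a generic arc is a compact $1$-manifold with the same two ends.

If $B\subset M$ and $K'$ is a competitor for $K$, then a loop in $M\setminus K'$ can be rerouted inside $B$ so as to miss $K$. So $L(K')\subset L(K)$, and $K$ is minimal in $M$.

Near a point of $\pa H$ use normal coordinates, in which $M=\{x_n>0\}$. Reflect $\overline K$ and the metric across the \emph{mirror} $\{x_n=0\}$, and call the doubled set $\hat K$. A path which misses $\hat K$ can be folded and then pushed into $\{x_n>0\}$. Hence each open half of a competitor for $\hat K$ defines a set $K'$ with $L(K')\subset L(K)$. Adding the two resulting inequalities shows that $\hat K$ is minimal for the doubled metric. Away from $\pa H$ we put $\hat K=K$.

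\medskip\noindent
\emph{Step 2: blow-up limits.} Let $x_i\to x$, $R_i\to0$ and $S_i:=(\hat K-x_i)/R_i$, in coordinates which are isometric at $x$. The sets $S_i$ are quasiminimal with constants tending to $1$. By the limiting theorem of \cite{Lab}, a subsequence satisfies $\H^d\res S_i\stackrel{*}{\rightharpoonup}\H^d\res S$, where $S$ is minimal under Lipschitz deformations and hence stationary. By the density bounds, $S_i\to S$ locally in the Hausdorff distance. By a diagonal argument, the tangent cones of $S$ are again such \emph{blow-up limits}.

The set $S$ is also minimal in the sense of Step 1. Let $S'$ be a competitor, and enlarge $B'$ so that $S'=S$ near $\pa B'$ and $\H^d(S\cap\pa B')=0$. Let $\Gamma_\e$ be the closed $\e$-neighbourhood of $S\cap\pa B'$ in $\pa B'$. The set $\pa B'\setminus\Gamma_\e$ is covered by finitely many compact connected subsets of $B\setminus S$, lying in distinct components. These miss $S_i$ for large $i$. Therefore
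\[
(S_i\setminus B')\cup(S'\cap B')\cup\Gamma_\e
\]
is a competitor for $S_i$. Let $i\to\infty$, and then $\e\to0$.

\medskip\noindent
\emph{Step 3: proof of \emph{(a)}.} Let $S$ be a blow-up limit, or a rescaling of $\hat K$ at a small scale. Let $O_1,\dots,O_q$ be components of $B_2\setminus S$, and let $V$ be the union of the other components. We claim that, for some $\eta(q)>0$,
\begin{equation}\label{elim}
|V\cap B_1|<\eta(q)\quad\Longrightarrow\quad V\cap B_{1/2}=\emptyset.
\end{equation}
Put $\nu(r):=|V\cap B_r|$. Let $\Gamma_k$ be the set of regular points of $S\cap B_r$ which have $O_k$ on one side and $V$ on the other. Then $(S\setminus\Gamma_k)\cup(\overline V\cap\pa B_r)$ is a competitor, so $\H^d(\Gamma_k)\le C\nu'(r)$ for almost every $r$. Up to a null set, the essential boundary of $V$ in $B_r$ is $\bigcup_k\Gamma_k$. The isoperimetric inequality gives $\nu^{d/n}\le C(q+1)\nu'$, and \eqref{elim} follows by integration.

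Call $x$ \emph{tame} for $S$ if, for arbitrarily small $r$, only finitely many components of $B_{x,2r}\setminus S$ meet $B_{x,r/2}$. Suppose that for some blow-up limit $S_\infty$ of $S$ at $x$, only finitely many components of $B_2\setminus S_\infty$ meet $B_1$. Exhaust these components by compact connected sets. Then \eqref{elim} shows that $x$ is tame.

We show next that every blow-up limit which is a cone has finitely many complementary components. We argue by downward induction on the dimension of its spine, the subspace along which it is invariant. The claim is clear if this dimension is at least $d$. Otherwise consider the unit sphere orthogonal to the spine. At its points the tangent cones have larger spines, so these points are tame. The sphere is compact and meets every component, and the claim follows.

Thus every point of every blow-up limit is tame. Since $\overline B_1$ is compact, the same criterion shows that every point is tame for $\hat K$. Folding paths gives (a).

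\medskip\noindent
\emph{Step 4: proof of \emph{(b)}.} No blow-up limit equals the mirror. Otherwise the rescalings of $K$ would lie in $\{0<x_n<\e_i\}$ within $B_2$, with $\e_i\to0$. Replacing their part in $B_1$ by $\pa B_1\cap\{0<x_n\le\e_i\}$ does not enlarge $L(K)$. So their area in $B_1$ would tend to zero, contrary to Step 2.

Let $S$ be a blow-up limit. If the rescaled mirrors stay at bounded distance, $S$ is symmetric with respect to their limit. Call $y\in S$ \emph{good} in two cases:
\begin{itemize}
\item $y$ is off the mirror, and some tangent cone at $y$ is a hyperplane or $\mathbf Y$;
\item $y$ is on the mirror, and some tangent cone at $y$ is a hyperplane orthogonal to the mirror.
\end{itemize}
The set $\Sigma$ of the other points of $S$ has dimension at most $d-2$. Indeed, by Almgren's stratification \cite{White97}, outside a set of this dimension some tangent cone has a spine of dimension at least $d-1$. Being minimal, such a cone is a hyperplane or $\mathbf Y$. At a point of the mirror it is symmetric and, by the previous paragraph, has no sheet in the mirror. So it is either an orthogonal hyperplane, or a cone $\mathbf Y$ whose spine is transversal to the mirror. By Simon's theorem, the points of the latter kind form a $(d-2)$-manifold.

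Let $y\notin\Sigma$, and apply the three regularity theorems to the rescalings of $K$. (At a good point of the mirror their closures do touch the wall near $y$, since otherwise the interior monotonicity formula would exclude a mass ratio close to $\frac12$.) For large $i$, in a fixed ball about $y$, the rescaled set $X$ is bi-Lipschitz equivalent, with constant $2$, to one of the following: the empty set, the whole space, a half-space, a hyperplane, $\mathbf Y$, or the union of a half-space and an orthogonal hyperplane. The nonempty models are Lipschitz retracts of $\R^n$. This fixes $C_0$, and shows that $\rho/R_i$ is bounded below near $y$ for large $i$.

We deduce that there is $\delta>0$ with the following property. In every ball $B_{x,R}$ with $R\le\delta$, the set $\{\rho<\delta R\}$ is covered by finitely many balls of radii $r_kR$, where
\[
r_k\ge\delta,\qquad\sum_kr_k^\alpha\le\tfrac12.
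\]
If not, take counterexamples with $\delta_i\to0$ and pass to a blow-up limit. Since $\H^\alpha(\Sigma)=0$, we can cover $\Sigma\cap\overline B_1$ by open balls with $\sum r_k^\alpha\le\frac12$. Finitely many of these balls, and finitely many of the neighbourhoods found above, cover $\overline B_1$. This gives a contradiction for large $i$.

Let $\mathcal N(t)$ be the largest covering number in (b) over all $x$ and all $R\le\delta$. It is bounded for $t\ge\delta$. For $t<\delta$, each ball $B_{x,R}$ needs at most $\sum_k\mathcal N(t/r_k)$ balls. Induction gives $\mathcal N(t)\le Ct^{-\alpha}$. A ball of radius at most $1$ is covered by boundedly many balls of radius $\delta$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lip}]
\emph{Step 1: reduction to a cubical chain.} Take $(P,U)$, $\pi$ and $f$ from Lemma \ref{l:poly}, with $f$ the nearest point projection. Push $f$ into the interior of $H$, extend it to $P$, and take a Lipschitz cellular approximation in a fine cubical grid. After a dilation this is the unit grid. We obtain a Lipschitz cellular map $g:P\to\R^n$ such that $g(U)\subset\operatorname{int}H$ and $g|_U$ is Lipschitz homotopic to $f$ in $H$.

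It suffices to find a Lipschitz extension of $g|_U$ to $P$ whose image is $\H^d$-null outside $X$. The homotopy extension property then gives such an extension of $f$. We compose it with $\pi$ and extend the result to $\R^n$.

The chain $\beta:=\sum_cg_\#c\otimes\bar c$ is a finite cubical chain, and $\pa\beta$ is supported in $\operatorname{int}H$. Since $\ell(f,\R^n\setminus X)=0$, we have $\beta=\pa u$ in $\R^n\setminus X$. Here the $n$-chain $u$ is a locally constant function on $\R^n\setminus(X\cup\spt\beta)$ with values in $A$, and we may assume that it vanishes near infinity.

The function $u$ takes finitely many values. Indeed, in a small ball about a point of $\overline M$ we have $\beta=\pa u_0$, where $u_0$ takes finitely many values. The difference $u-u_0$ is constant on each component of the ball minus $X$. We conclude by Lemma \ref{l:reg}(a) and compactness.

\medskip\noindent
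\emph{Step 2: thickening $X$.} We claim that for a small $\e>0$ there is a Lipschitz map $\Phi:\R^n\to\R^n$ which fixes $X$ and sends
\[
X':=\{x:\dist(x,X)\le\e\rho(x)\}
\]
into $X$. Choose points $x_k\in X$ with $\rho_k:=\rho(x_k)>0$ such that the balls $B_{x_k,\rho_k/100}$ are disjoint and the balls $B_{x_k,\rho_k/20}$ cover $X\cap\{\rho>0\}$. The balls $B_{x_k,\rho_k/2}$ split into $q=q(n)$ disjoint families.

For each family define a map as follows. It is the identity outside the balls of the family. On $B_{x_k,\rho_k/4}$ it is the local retraction from the definition of $\rho$. In between we interpolate with a cut-off function. These $q$ maps are $C$-Lipschitz and fix $X$. Let $\Phi$ be their composition.

Let $x\in X'\setminus X$, and let $y\in X$ be a nearest point, say $y\in B_{x_k,\rho_k/20}$. The successive images of $x$ stay within $C^q\e\rho(x)$ of $y$. For small $\e$ they thus stay in $B_{x_k,\rho_k/4}$. So one of the maps sends the point into $X$, where it remains. This proves the claim.

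Since we can compose with $\Phi$, we may replace $X$ by $X'$ in our goal. From now on \emph{admissible} means Lipschitz and admissible with respect to $X'$, and $\Pi$ is defined with such simplices.

\medskip\noindent
\emph{Step 3: the triangulation and the tree.} Let $\mathcal Q$ be the family of maximal dyadic cubes $Q$ with $\diam Q\le\e\min_Q\rho$. They tile $\{\rho>0\}$ and have side less than $1$. Touching cubes have sides in ratio at most $2$, and a cube which meets $X$ lies in $X'$. Subdivide them barycentrically to get a triangulation $\W$ of $\{\rho>0\}$, with finitely many patterns up to similarity. Chains of $\W$ will now have bounded coefficients, and will be supported in a fixed large cube $Q_0$ with integer vertices. For a cubical chain $b$, let $\hat b$ be the chain of $\W$ which subdivides its part in $\{\rho>0\}$.

Let $w$ be the $n$-chain equal to $u$ on the cubes of $\mathcal Q$ which miss $X$, and to $0$ on the others. Then
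\begin{equation}\label{split}
\hat\beta=\pa w+\tau,\qquad\spt\tau\subset X',
\end{equation}
and by Step 1 the coefficients of these chains take finitely many values in $A$.

Fix a small number $\theta=2^{-p}$. The nodes of level $k\ge0$ are the dyadic cubes $v\subset Q_0$ of side $\theta^k$ which strictly contain a cube of $\mathcal Q$. The roots are the unit cubes of $Q_0$. A node satisfies $\min_v\rho<\e^{-1}\diam v$. So infinite branches shrink to points of $X$. Moreover, by Lemma \ref{l:reg}(b), a node has at most $C\theta^{-\alpha}$ children, with $C$ independent of $\theta$.

Since $\alpha<d-1$, we can choose $\theta$ so small that $C\theta^{-\alpha}$ disjoint cubes of side $2\theta$ fit in the interior of one half of $I^{d-1}$, and likewise in $I^d$. Constants may depend on $\theta$ from now on.

For each simplex choose a cube of $\mathcal Q$ in $Q_0$ which contains it. The home of the simplex is the smallest node which strictly contains this cube. A node of level $k$ is the home of boundedly many simplices, all of size comparable to $\theta^k$. The homes of two touching simplices have levels differing by at most one.

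\medskip\noindent
\emph{Step 4: Lipschitz bounds in Section \ref{s:ext}.} Consider a family of admissible chains, each of which is assigned a level $k$. Call it \emph{uniform} if, for some $J$, each chain has support of diameter at most $J\theta^k$ and is a sum of at most $J$ terms $\pm\zeta$, where $\zeta$ is a $J\theta^k$-Lipschitz singular simplex. Call a family of relations $z\sim z'$ uniform if the cycles and the bounding chains together form a uniform family.

Suppose that the data of Lemma \ref{l:hur} are uniform, and that the cubes $I_i$ range over finitely many configurations. Then only finitely many complexes $W$ and lifts occur. We extend $\omega$ by \eqref{cone} itself, which is now admissible. We choose the maps into $W'$ piecewise affine, once for each case. The maps produced by the lemma are then $C\theta^k$-Lipschitz, and the relations in (a) are uniform.

Suppose next that the relations in Lemma \ref{l:rec} are uniform, for a subtree of the tree of Step 3. We can give $I_{v'}$ exactly $\theta$ times the side of $I_v$. Then all the pieces of the map constructed there have the same Lipschitz bound. Stopping at level $k$ and filling the remaining cubes by cones gives equi-Lipschitz maps, which converge to it uniformly. So this map is Lipschitz. Applying this below each node shows that the relations $z_v\sim0$ are uniform.

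Finally, in the construction of $s_v(a)$ give the subcubes of the children side $2\theta$, and put the boundedly many subcubes of the simplices in the other half of $I^{d-1}$. By the same argument, $s_v(a)$ is $C\theta^k$-Lipschitz for $v$ of level $k$. The relations \eqref{pinch} are uniform, and hence so are the relations \eqref{add}. The constants depend only on the bound for the coefficients. Thus $\sigma(a):=[\sigma_0(a)]\in\Pi(\R^n)$ is additive.

\medskip\noindent
\emph{Step 5: conclusion.} We check three properties of $\sigma$, for chains with bounded integer coefficients.

First, $\sigma(a)=0$ if $\spt a\subset X'$. In this case the simplices of $a$ are admissible. So \eqref{pinch} becomes $s_v(a)\sim\sum s_{v'}(a)$, uniformly, and Lemma \ref{l:rec} applies.

Second, $\sigma$ vanishes on the boundary of any $n$-chain $w$. For $v$ of level $k$ put $z_v:=\sigma_k(\pa w_v)$, with $w_v$ and $w_v^0$ as in Lemma \ref{l:sum}. The simplices of $\pa w_v$ lie in $v$ and have homes of level at least $k-1$. So $z_v$ has boundedly many terms and lies in $7v$. By \eqref{pinch} and \eqref{add} we have, uniformly in $7v$,
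\[
z_v\sim\sigma_{k+2}(\pa w_v)\sim\sum_{v'}\sigma_{k+2}(\pa w_{v'})+\sigma_{k+2}(\pa w_v^0)\sim\sum_{v'}z_{v'},
\]
because $\sigma_{k+2}(\pa w_v^0)=\pa\pa w_v^0=0$. Lemma \ref{l:rec} applies again.

Third, $\sigma(\hat e)=[\pa e]$ for every $d$-face $e\subset Q_0$ of the unit grid. Choose a root having $e$ as a face. Consider the nodes $v$ below it which have a face $e_v\subset e$, and put $z_v:=\pa e_v-\sigma_k(\hat e_v)$. The face $e_v$ is the union of the faces $e_{v'}$ and of boundedly many simplices of $\W$, whose homes have level at most $k+1$. As before, $z_v\sim\sum z_{v'}$ uniformly in $7v$, and Lemma \ref{l:rec} applies.

Since $g$ is cellular, $g|_{\pa c}$ is homologous to $\pa(g_\#c)$ within the $(d-1)$-skeleton of the grid. By the three properties and \eqref{split},
\[
\sum_c[g|_{\pa c}]\otimes\bar c=(\sigma\otimes\Id)(\hat\beta)=0.
\]
This is \eqref{obstr} for Lipschitz maps. Step 3 of the proof of Theorem \ref{t:ext} now gives a Lipschitz extension of $g|_U$ whose image is $\H^d$-null outside $X'$. Composing it with $\Phi$ completes the proof.
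\end{proof}

\begin{thebibliography}{99}

\bibitem{All} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).

\bibitem{Alm68} F.~J. Almgren, \emph{Existence and regularity almost everywhere of solutions to elliptic variational problems among surfaces of varying topological type and singularity structure}, Ann. of Math. 87 (1968).

\bibitem{Bra} J. Brazas, \emph{Sequential $n$-connectedness and infinite factorization in higher homotopy groups}, arXiv:2103.13456.

\bibitem{CES} M. Colombo, N. Edelen, L. Spolaor, \emph{The singular set of minimal surfaces near polyhedral cones}, J. Differential Geom. 120 (2022); arXiv:1709.09957.

\bibitem{David09} G. David, \emph{H\"older regularity of two-dimensional almost-minimal sets in $\R^n$}, Ann. Fac. Sci. Toulouse Math. 18 (2009).

\bibitem{David14} G. David, \emph{Should we solve Plateau's problem again?}, in Advances in Analysis: The Legacy of Elias M. Stein, Princeton Univ. Press, 2014.

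\bibitem{DL} G. David, C. Labourie, \emph{Existence for the sliding Plateau problem}, lecture slides, Cortona, 2021.

\bibitem{DLDRG} C. De Lellis, A. De Rosa, F. Ghiraldin, \emph{A direct approach to the anisotropic Plateau problem}, Adv. Calc. Var. 12 (2019).

\bibitem{DGM} C. De Lellis, F. Ghiraldin, F. Maggi, \emph{A direct approach to Plateau's problem}, J. Eur. Math. Soc. 19 (2017).

\bibitem{DDG16} G. De Philippis, A. De Rosa, F. Ghiraldin, \emph{A direct approach to Plateau's problem in any codimension}, Adv. Math. 288 (2016).

\bibitem{DDG} G. De Philippis, A. De Rosa, F. Ghiraldin, \emph{Existence results for minimizers of parametric elliptic functionals}, J. Geom. Anal. 30 (2020); arXiv:1704.07801.

\bibitem{DK} A. De Rosa, S. Kolasi\'nski, \emph{Equivalence of the ellipticity conditions for geometric variational problems}, Comm. Pure Appl. Math. 73 (2020); arXiv:1810.07262.

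\bibitem{EK} K. Eda, K. Kawamura, \emph{Homotopy and homology groups of the $n$-dimensional Hawaiian earring}, Fund. Math. 165 (2000).

\bibitem{Fang} Y. Fang, \emph{Local $C^{1,\beta}$-regularity at the boundary of two dimensional sliding almost minimal sets in $\R^3$}, Trans. Amer. Math. Soc. Ser. B 8 (2021).

\bibitem{FK} Y. Fang, S. Kolasi\'nski, \emph{Existence of solutions to a general geometric elliptic variational problem}, Calc. Var. Partial Differential Equations 57 (2018); arXiv:1704.06576.

\bibitem{GJ} M. Gr\"uter, J. Jost, \emph{Allard type regularity results for varifolds with free boundaries}, Ann. Scuola Norm. Sup. Pisa 13 (1986).

\bibitem{HP} J. Harrison, H. Pugh, \emph{General methods of elliptic minimization}, Calc. Var. Partial Differential Equations 56 (2017).

\bibitem{Lab} C. Labourie, \emph{Weak limits of quasiminimizing sequences}, J. Geom. Anal. 31 (2021); arXiv:2002.08876.

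\bibitem{LT} C. Labourie, Y. Teplitskaya, \emph{Optimal regularity for quasiminimal sets of codimension one in $\R^2$ and $\R^3$}, arXiv:2411.07210.

\bibitem{MT} U. Massari, I. Tamanini, \emph{Regularity properties of optimal segmentations}, J. Reine Angew. Math. 420 (1991).

\bibitem{Mel} S.~A. Melikhov, \emph{Steenrod homotopy}, Russian Math. Surveys 64 (2009); arXiv:0812.1407.

\bibitem{Mun} J.~R. Munkres, \emph{Elements of Algebraic Topology}, Addison-Wesley, 1984.

\bibitem{Sim} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).

\bibitem{Ste} N.~E. Steenrod, \emph{Regular cycles of compact metric spaces}, Ann. of Math. 41 (1940).

\bibitem{WY} S. Wenger, R. Young, \emph{Lipschitz homotopy groups of the Heisenberg groups}, Geom. Funct. Anal. 24 (2014).

\bibitem{White83} B. White, \emph{Existence of least-area mappings of $N$-dimensional domains}, Ann. of Math. 118 (1983).

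\bibitem{White84} B. White, \emph{Mappings that minimize area in their homotopy classes}, J. Differential Geom. 20 (1984).

\bibitem{White97} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997).

\end{thebibliography}

\end{document}
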